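# A SHORT PROOF, IN EVERY GENUS, OF GENESTIER'S THEOREM ON SEMI-STABLE MODELS OF SIEGEL VARIETIES OF LEVEL $\Gamma_0(p)$

Claude

*Autonomous unpublished manuscript*

## 0. — Introduction

Fix a prime $p$, possibly $2$, and an integer $N\ge 3$ prime to $p$. Let $\mathcal S(g,N,p)$ be the moduli scheme over $\mathbb Z_p$ of principally polarized abelian schemes $A$ of dimension $g$, with a symplectic level $N$ structure and a complete isotropic flag of finite flat subgroups of $A[p]$. Its singularities are those of the local model $\mathbb M_g$, and for $g\ge2$ they are worse than semi-stable.

De Jong resolved them for $g=2$ (see [G, §0]). Genestier [G] then defined a scheme $\widetilde{\mathcal L}_g$ by blowing up the Lagrangian Grassmannian along the Schubert varieties of its special fibre, in order of dimension. He proved the following statement for $g\le3$, and asked whether that restriction is needed. We give a shorter proof, which does not depend on $g$ (see Theorem 2.3.2).

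**THEOREM.** — *For every $g\ge1$, the scheme $\widetilde{\mathcal L}_g$ is semi-stable over $\mathbb Z_p$, and the rational map $\widetilde{\mathcal L}_g\dashrightarrow\mathbb M_g$ is defined everywhere.*

Genestier's proof for $g=3$ is the only earlier one known to me. It writes down equations for six successive blow-ups, tests their centres with Jacobian matrices, and extends the map by computing Plücker coordinates.

We replace these computations by one observation. Write $t$ for $p$ and treat it as a variable, and let $n$ denote coordinates transversal to a Schubert cell. The Schubert varieties are cones in $n$, and each base ideal of the rational map is generated by forms in $(n,t)$ *of a single degree*. Blowing up the cell substitutes $(\lambda n,\lambda t)$ for $(n,t)$, so it reproduces all these data up to a power of $\lambda$. Its only effects are to remove the cell and to turn the equation $t=p$ into $t\lambda=p$. At the end the equation is $t\lambda_1\cdots\lambda_k=p$, and no base point is left.

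Several ingredients are borrowed. The product structure along a Schubert cell is that of [KL, Lemma A.4], and it is well known that the slices are cones in a cominuscule flag variety (see for instance [GK]). The principle that blowing up a conical stratification yields normal crossings is due to MacPherson and Procesi [MP]. From [G] come the construction itself, the use of homogeneous coordinates on a blow-up, the use of Plücker coordinates, and the passage to the Siegel variety. For other parahoric levels there are resolutions by Faltings [Fa] and by Yang, Zachos and Zhao [YZZ1, YZZ2]. The latter authors use an induction on the size of a matrix in which, as here, the equation for the uniformizer gains a factor at each step. No result of these papers is assumed in our proofs.

Sections 1 and 2 fix notation and state the theorem, which is proved in Section 3. Section 4 transfers it to $\mathcal S(g,N,p)$.

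## 1. — Background on the local model

**1.1.** — Schemes and products are over $\mathbb Z_p$. Put $d=g(g+1)/2$ and $s^*=2g+1-s$. Give $\mathbb Q_p^{2g}$ the alternating form with $\langle e_s,e_{s^*}\rangle=1$ for $s\le g$ and $\langle e_s,e_r\rangle=0$ for $r\ne s^*$. For $0\le i\le g$, let $V_i$ be the lattice with basis
$$e_1,\dots,e_{2g-i},\ p^{-1}e_{2g-i+1},\dots,p^{-1}e_{2g}.$$
In these bases, the inclusion $V_0\to V_i$ multiplies the last $i$ coordinates by $p$.

The Iwahori group scheme $\mathcal I$ is the automorphism group of the chain $V_0\to\dots\to V_g$ with the forms $\langle\,,\rangle$ on $V_0$ and $p\langle\,,\rangle$ on $V_g$. It is affine and smooth ([RZ, Theorem 3.16]).

**1.2.** — Let $\mathrm{Gr}_i$ be the Grassmannian of rank $g$ subbundles of $V_i$. The local model $\mathbb M_g\subset\prod_i\mathrm{Gr}_i$ is the closed subscheme of families $(\omega_i)$ such that $\omega_i$ maps into $\omega_{i+1}$ and $\omega_0,\omega_g$ are isotropic. Let $\mathcal M_g\subset\mathbb M_g$ be the schematic closure of its generic fibre. The group $\mathcal I$ acts on both.

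**1.3.** — De Rham cohomology and its Hodge filtration give a diagram
$$\mathcal S(g,N,p)\longleftarrow\mathcal T\xrightarrow{\ f\ }\mathbb M_g,$$
where $\mathcal T$ is an $\mathcal I$-torsor over $\mathcal S(g,N,p)$ and $f$ is smooth and $\mathcal I$-equivariant ([dJ, §§3–4], [RZ, Chapter 3]). This is used only in Section 4.

## 2. — The resolution of the local model

**2.1.** — Let $\mathcal L=\mathcal L_g$ be the Grassmannian of Lagrangian subbundles of $V_0$. It is smooth and projective of relative dimension $d$. The projection $\mathrm{pr}_0:\mathcal M_g\to\mathcal L$ is an isomorphism on generic fibres.

**2.2.** — Let $B\subset\mathrm{Sp}(V_0)$ be the lower triangular Borel subgroup. The letters $S,T$ denote subsets of $\{1,\dots,2g\}$ containing exactly one element of each pair $\{s,s^*\}$. Let $x_S\in\mathcal L(\mathbb Z_p)$ be the span of the $e_s$, $s\in S$. Its $B$-orbit $\mathcal C_S$ is a Schubert cell, whose relative dimension we denote by $\ell(S)$. The schematic closure $\mathcal L_S$ of $\mathcal C_S$ is a Schubert variety.

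We use the Bruhat decomposition: the cells partition $\mathcal L$, and $\mathcal L_S\setminus\mathcal C_S$ is a union of cells of smaller dimension. The only cell of dimension $d$ is the open cell $\mathcal C_{\{1,\dots,g\}}$.

**2.3.** — As in [G], *semi-stable* means étale locally isomorphic to a scheme $\operatorname{Spec}\mathbb Z_p[t_1,\dots,t_b]/(t_1\cdots t_a-p)$.

Call a scheme of finite type *strictly semi-stable* at a point of its special fibre if the local ring has a regular system of parameters $t_1,\dots,t_b$ with $p=t_1\cdots t_a$. At a closed point, such parameters define an étale map to the scheme above: it is unramified, and it is flat because both local rings are regular of dimension $b$. So a scheme with smooth generic fibre which is strictly semi-stable along its special fibre is semi-stable.

**Construction 2.3.1** ([G, 2.4.1]). — Put $Y_0=\mathcal L$ and $Z_{T,0}=\mathcal L_T\otimes\mathbb F_p$. For $0\le j<d$, let $Y_{j+1}$ be the blow-up of $Y_j$ along
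$$\bigcup_{\ell(S)=j}Z_{S,j},$$
and let $Z_{T,j+1}$ be the strict transform of $Z_{T,j}$. Thus $Z_{T,j}$ is empty when $\ell(T)<j$. Set $\widetilde{\mathcal L}_g=Y_d$, and write $\pi$ for each projection $Y_j\to\mathcal L$.

Modulo $p$, the group $\mathcal I$ preserves the kernels of the maps $V_0/p\to V_i/p$, so it acts on $\mathcal L\otimes\mathbb F_p$ through $B$. The $Z_{T,0}$ are therefore $\mathcal I$-stable. Since $\mathcal I$ is flat, its action lifts successively to each $Y_j$ and preserves the $Z_{T,j}$.

**THEOREM 2.3.2.** — *Let $g\ge1$.*

*1) The scheme $\widetilde{\mathcal L}_g$ is semi-stable, and even strictly so.*

*2) There is a unique morphism $R:\widetilde{\mathcal L}_g\to\mathcal M_g$ with $\mathrm{pr}_0\circ R=\pi$. It is projective, $\mathcal I$-equivariant, and an isomorphism on generic fibres.*

## 3. — Proof of Theorem 2.3.2

**3.1. — Homogeneity.** Let $W$ be a scheme with a morphism $x:W\to\mathcal L$ and a function $t$. For $0\le i\le g$ we define an ideal
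$$J_i(x,t)\subset\mathcal O_W .$$
Locally, choose a $2g\times g$ matrix whose columns form a basis of the Lagrangian $x$, multiply its last $i$ rows by $t$, and take the ideal of $g\times g$ minors. This is independent of the basis and compatible with pull-back. It is the unit ideal wherever $t$ is invertible. For $t=p$, the minors are the Plücker coordinates of the rational map to $\mathrm{Gr}_i$.

Fix $S$. Let $\Omega_S\subset\mathcal L$ be the open set of Lagrangians having a basis
$$e_s+\sum_{r\notin S}a_{rs}e_r\qquad(s\in S).$$
The isotropy conditions are the linear equations $a_{rs}=\pm a_{s^*r^*}$ for $r\neq s^*$. Write $a=c+n$, where $c$ keeps the entries with $r>s$ and $n$ keeps those with $r<s$. Since $r<s$ is equivalent to $s^*<r^*$, no equation mixes $c$ and $n$. We obtain a product of affine spaces
$$\Omega_S=\mathcal C_S\times\mathcal N_S,\qquad x=(c,n),$$
in which $n=0$ is the usual echelon description of the cell $\mathcal C_S$. Let $\kappa_i(S)$ be the cardinality of $S_i=\{s\in S: s>2g-i\}$.

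**LEMMA 3.1.1.** — *1) For every $T$ we have $\mathcal L_T\cap\Omega_S=\mathcal C_S\times K_T$, where $K_T\subset\mathcal N_S$ is defined by a homogeneous ideal. Moreover $K_S=\{0\}$.*

*2) For every $(c,n):W\to\Omega_S$ and all functions $t,\lambda$ on $W$,*
$$J_i\big((c,\lambda n),\lambda t\big)=\lambda^{\kappa_i(S)}\,J_i\big((c,n),t\big).$$
*If $S=\{1,\dots,g\}$, then $J_i((c,n),t)$ is the unit ideal.*

*Proof.* 1) For $c\in\mathcal C_S$, consider the map that fixes $e_r$ for $r\notin S$ and sends $e_s$ to $e_s+\sum_r c_{rs}e_r$ for $s\in S$. It belongs to $B$ and acts on $\Omega_S$ as translation by $c$. As $\mathcal L_T$ is $B$-stable, this gives the product decomposition.

Next let $\lambda\in\mathbb G_m$ fix $e_s$ for $s\in S$ and multiply the other basis vectors by $\lambda$. This symplectic similitude normalizes $B$ and fixes $x_T$, so it preserves $\mathcal L_T$. It acts on $\Omega_S$ by $a\mapsto\lambda a$, so the ideal of $K_T$ is homogeneous. Finally, $K_S=\{0\}$ because $\mathcal C_S$ is closed in $\Omega_S$.

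2) Compute $J_i$ with the basis above. The rows indexed by $S\setminus S_i$ are unit vectors. Deleting them, together with the corresponding columns, does not change the ideal of maximal minors. The remaining columns are indexed by $S_i$, and the rows indexed by $S_i$ form the block $t\cdot\mathrm{Id}$. The other rows of index $>2g-i$ are divisible by $t$, so they are combinations of the rows of this block and can be deleted too. Hence $J_i((c,n),t)$ is generated by the minors of size $\kappa_i(S)$ of
$$\begin{pmatrix}(a_{rs})\\ t\cdot\mathrm{Id}\end{pmatrix},\qquad r\notin S,\quad s\in S,\quad r\le 2g-i<s .$$
Here $r<s$, so every entry is a linear form in $(n,t)$. The formula follows. For $S=\{1,\dots,g\}$ we have $\kappa_i(S)=0$, and the ideal is $(1)$. $\square$

**3.2. — One blow-up.** For $k\ge0$ put
$$D_k=\operatorname{Spec}\mathbb Z_p[t,\lambda_1,\dots,\lambda_k]/(t\lambda_1\cdots\lambda_k-p).$$
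Its subscheme $t=0$ is the affine space $\mathbb A^k_{\mathbb F_p}$ with coordinates $\lambda_1,\dots,\lambda_k$. Writing $\lambda=\lambda_{k+1}$, define
$$\psi:\Omega_S\times D_{k+1}\to\Omega_S\times D_k,\qquad(c,n,t,\lambda_1,\dots,\lambda_k,\lambda)\mapsto(c,\lambda n,\lambda t,\lambda_1,\dots,\lambda_k).$$

**LEMMA 3.2.1.** — *The blow-up of $X=\Omega_S\times D_k$ along $n=t=0$ is covered by open sets $X_l$ such that each $X_l\times\mathbb G_m$ is isomorphic to an open subscheme of $\Omega_S\times D_{k+1}$. Under this isomorphism the projection to $X$ is $\psi$, and the exceptional divisor is $\lambda=0$.*

*Proof.* Let $z_1,\dots,z_q$ be the coordinates of $\mathcal N_S$ together with $t$. They form a regular sequence on $X$ in any order. So the standard open sets $X_l$ of the blow-up are obtained from $X$ by adjoining variables $w_h$, for $h\ne l$, with relations $z_h=z_lw_h$ ([F, Lemma A.6.1]).

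Through $\psi$, the scheme $\Omega_S\times D_{k+1}$ is obtained from $X$ by adjoining variables $\lambda,z'_1,\dots,z'_q$ with relations $z_h=\lambda z'_h$. The formulas $w_h=z'_h/z'_l$ and $\lambda=z_l/z'_l$ identify its open set $z'_l\ne0$ with $X_l\times\mathbb G_m$, the coordinate on $\mathbb G_m$ being $z'_l$. $\square$

**3.3. — The induction.** A *chart* of $Y_j$ is an open subscheme $U\subset Y_j\times\mathbb G_m^k$, for some $k\ge0$, together with an open immersion
$$(x,t,\lambda_1,\dots,\lambda_k):U\hookrightarrow\mathcal L\times D_k,$$
such that the projection $\varphi:U\to Y_j$ satisfies the following two conditions.

(a) For every $T$, we have $\varphi^{-1}(Z_{T,j})=\{t=0,\ x\in\mathcal L_T\}$ as subschemes of $U$.

(b) For every $i$, we have $J_i(\pi\varphi,p)=\mu_i\,J_i(x,t)$ for some monomial $\mu_i$ in $\lambda_1,\dots,\lambda_k$.

The two maps $x$ and $\pi\varphi$ from $U$ to $\mathcal L$ are different in general. Note that $\varphi$ is smooth, and that an open subscheme of a chart is a chart.

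**PROPOSITION 3.3.1.** — *For $0\le j\le d$, the images of the charts cover $Y_j$.*

*Proof.* For $j=0$, take $k=0$, $U=\mathcal L$, $x=\mathrm{id}$ and $t=p$.

Assume the statement for some $j<d$. Let $y'\in Y_{j+1}$ lie over $y\in Y_j$, and choose a chart $U$ of $Y_j$ with a point $u$ over $y$. If $y$ is outside the centre of the blow-up, a neighbourhood of $u$ in $U$ is already a chart of $Y_{j+1}$.

Suppose then that $y\in Z_{S,j}$ with $\ell(S)=j$. By (a), $t(u)=0$ and $x(u)\in\mathcal L_S$. Again by (a), $x(u)\notin\mathcal L_T$ when $\ell(T)<j$, since $Z_{T,j}$ is then empty. Hence $x(u)$ lies in $\mathcal C_S$, and so in no other Schubert variety of dimension $j$. Shrink $U$ so that $x(U)$ is contained in $\Omega_S$ and avoids these other Schubert varieties. Now $U$ is open in $X=\Omega_S\times D_k$, and by (a) the centre pulls back to the subscheme $n=t=0$.

Blowing up commutes with flat base change. So $\widetilde U=U\times_{Y_j}Y_{j+1}$ is open both in $Y_{j+1}\times\mathbb G_m^k$ and in the blow-up of Lemma 3.2.1. Choose $X_l$ containing a point of $\widetilde U$ over $y'$, and put
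$$U'=(\widetilde U\cap X_l)\times\mathbb G_m .$$
This scheme is open both in $Y_{j+1}\times\mathbb G_m^{k+1}$ and in $\Omega_S\times D_{k+1}$, and it maps to $U$ by $\psi$. The image of its projection $\varphi':U'\to Y_{j+1}$ contains $y'$. We check the two conditions in the coordinates $(c,n,t,\lambda_1,\dots,\lambda_k,\lambda)$ of $U'$.

(a) The strict transform $Z_{T,j+1}$ is the schematic closure of the part of the inverse image of $Z_{T,j}$ outside the exceptional divisor. Since $\varphi'$ is flat, $\varphi'^{-1}(Z_{T,j+1})$ is the schematic closure in $U'$ of
$$\{\lambda\ne0,\ \lambda t=0,\ \lambda n\in K_T\}=\{\lambda\ne0,\ t=0,\ n\in K_T\},$$
where the equality holds because $K_T$ is a cone. The closed subscheme $\{t=0,\ n\in K_T\}$ of $U'$ is open in $\mathcal C_S\times K_T\times\mathbb A^{k+1}_{\mathbb F_p}$. On it $\lambda$ is a non-zero-divisor, being a coordinate of the last factor. This subscheme is therefore the closure in question, which proves (a).

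(b) Pull back condition (b) for $U$ along $\psi$ and apply Lemma 3.1.1:
$$J_i(\pi\varphi',p)=\mu_i\,J_i\big((c,\lambda n),\lambda t\big)=\mu_i\lambda^{\kappa_i(S)}J_i\big((c,n),t\big).\qquad\square$$

**3.4. — Semi-stability.** A chart is open in $\mathcal L\times D_k$, so it is strictly semi-stable along its special fibre. The generic fibre of $Y_d$ is that of $\mathcal L$. Part 1) of the theorem thus follows from Proposition 3.3.1 and the next standard fact, applied with $H=\mathbb G_m^k$.

**LEMMA 3.4.1.** — *Let $Y$ be of finite type over $\mathbb Z_p$, and let $H$ be smooth over $\mathbb Z_p$ with geometrically connected fibres. If $Y\times H$ is strictly semi-stable at a point $u$, then $Y$ is strictly semi-stable at the image $y$ of $u$.*

*Proof.* The map of local rings $(O,\mathfrak m)\to(O',\mathfrak m')$ at $y$ and $u$ is flat. So $O$ is regular, hence factorial. Write $p=t_1\cdots t_a$ with each $t_h$ prime in $O$. Then $t_h$ stays prime in $O'$, because $O'/t_h$ is a local ring of the integral scheme $\operatorname{Spec}(O/t_h)\times H$. By unique factorization in $O'$ and the hypothesis, $t_1,\dots,t_a$ are linearly independent in $\mathfrak m'/\mathfrak m'^2$. Hence they are linearly independent in $\mathfrak m/\mathfrak m^2$. $\square$

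**3.5. — The morphism $R$.** On a chart of $Y_d$, each $J_i(x,t)$ is the unit ideal. This is clear at points where $t\neq0$. At a point where $t=0$, condition (a) forces $x$ into the open cell, because $Z_{T,d}$ is empty for $\ell(T)<d$, and the last assertion of Lemma 3.1.1 applies.

By (b), the ideal $J_i(\pi,p)$ therefore pulls back on each chart to the ideal generated by the non-zero-divisor $\mu_i$. The charts form a flat cover of $Y_d$, so $J_i(\pi,p)$ is invertible. Dividing the Plücker coordinates by a local generator of this ideal, we obtain a morphism from $Y_d$ to the projective space of lines in $\Lambda^gV_i$. It extends the given map on the generic fibre.

The product of these morphisms sends the generic fibre into the closed subscheme $\mathcal M_g$, by the inverse of $\mathrm{pr}_0$. As $Y_d$ is flat over $\mathbb Z_p$, its generic fibre is schematically dense, so the product factors through a morphism $R:Y_d\to\mathcal M_g$.

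The identity $\mathrm{pr}_0\circ R=\pi$, uniqueness and equivariance all hold on generic fibres. They hold everywhere because $Y_d$ and $\mathcal I\times Y_d$ are flat and the targets are separated. Finally, $R$ is projective because $Y_d$ is projective over $\mathbb Z_p$. This proves Theorem 2.3.2. $\square$

*Remarks.* 1) The proof of Proposition 3.3.1 also shows that the $Z_{S,j}$ with $\ell(S)=j$ are pairwise disjoint and smooth over $\mathbb F_p$. This is stated in [G, 2.4] for $g\le3$.

2) For $g=3$, the centres correspond to $S=456,\ 356,\ 246,\ 236,\ 145,\ 135,\ 124$, for which $\kappa_3(S)=3,2,2,1,2,1,1$. These are exactly the exponents of the common factor of the twenty Plücker coordinates computed in [G, 3.4.3].

3) The argument applies equally to the ordinary Grassmannian and the linear local model of [G, 2.4, Remark 3]. One drops the isotropy conditions, and on the open cell $J_i(x,t)$ is generated by a power of $t$, which is still an invertible ideal. This is at variance with the report in [Go, Introduction] that the map does not extend for $\mathrm{Gr}(2,5)$. The tower as defined there stops before the last blow-up, that of the Schubert divisor, which is indispensable. I have not checked the calculations of [Go] and do not know whether this explains the difference.

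## 4. — Application: a semi-stable model of the Siegel variety

Write $\mathcal S=\mathcal S(g,N,p)$. Following [G, §4], form
$$\widetilde{\mathcal T}=\mathcal T\times_{\mathbb M_g}\widetilde{\mathcal L}_g$$
with the diagonal action of $\mathcal I$.

**THEOREM 4.1.** — *For every $g\ge1$, the quotient $\widetilde{\mathcal S}=\widetilde{\mathcal T}/\mathcal I$ is a scheme, and the following hold.*

*1) It is semi-stable, and each of its points has an étale neighbourhood which is also étale over $\widetilde{\mathcal L}_g$.*

*2) The morphism $\widetilde{\mathcal S}\to\mathcal S$ is projective and is an isomorphism on generic fibres.*

*Proof.* The ideals of the exceptional divisors in Construction 2.3.1 are $\mathcal I$-equivariant line bundles. A suitable product of powers of their pull-backs to $\widetilde{\mathcal L}_g$ is ample relative to $\mathcal L$, hence also relative to $\mathbb M_g$. So $\widetilde{\mathcal T}\to\mathcal T$ carries an equivariant relatively ample line bundle. Faithfully flat descent is effective for schemes equipped with such a bundle ([SGA1, VIII, 7.8]). Thus $\widetilde{\mathcal T}$ descends along the torsor $\mathcal T\to\mathcal S$ to a projective $\mathcal S$-scheme $\widetilde{\mathcal S}$. Its generic fibre is that of $\mathcal S$ by Theorem 2.3.2. This gives 2).

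Since $f$ is smooth, $\widetilde{\mathcal T}$ is smooth over $\widetilde{\mathcal L}_g$, hence strictly semi-stable. Étale locally on $\mathcal S$, it is the product $\widetilde{\mathcal S}\times\mathcal I$. Lemma 3.4.1, with $H$ the fibrewise identity component of $\mathcal I$, shows that $\widetilde{\mathcal S}$ is semi-stable.

Finally, take an $\overline{\mathbb F}_p$-point of $\widetilde{\mathcal T}$. Its images in $\widetilde{\mathcal S}$ and $\widetilde{\mathcal L}_g$ lie on the same number of branches of the special fibre, because both projections are smooth. Both schemes are semi-stable of relative dimension $d$, so these two images have a common étale neighbourhood. On the generic fibres, which are smooth of dimension $d$, the assertion is clear. $\square$
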